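\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M_{-1}}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\dd}{\mathbf d}
\newcommand{\tl}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\na}{\nabla}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Rea}{Re}

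\begin{document}
\title[Global existence for generic targets]{Flowing maps to minimal surfaces: Global existence for generic targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Teichm\"uller harmonic map flow has a unique weak solution with non-increasing energy up to the first time at which a closed geodesic of the domain collapses. We show that for a generic metric on a closed target of dimension at least five, no geodesic collapses in finite time, whatever the genus, the coupling constant and the initial data. Below any given energy level this holds for an open and dense set of target metrics. We first show that degeneration is excluded, in every dimension, by a linear quantisation estimate for the energy of almost minimal spheres. Independently, we prove this estimate for generic targets, with no restriction on the number of bubbles or on their multiplicities.
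\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed oriented surface of genus $\gamma\geq2$, let $\M$ be the set of smooth hyperbolic metrics on $M$, and let $(N,G)$ be a closed smooth Riemannian manifold. The Teichm\"uller harmonic map flow of Rupflin and Topping \cite{RT} moves a map $u:M\to N$ and a metric $g\in\M$ according to
\begin{equation}\label{flow}
\pt u=\tau_g(u),\qquad \pt g=\frac{\eta^2}4\Rea\big(P_g\Phi(u,g)\big).
\end{equation}
Here $\tau_g(u)$ is the tension field, $\Phi(u,g)$ is the Hopf differential, $P_g$ is the $L^2$-orthogonal projection onto holomorphic quadratic differentials, and $\eta>0$ is a constant. Along smooth solutions the energy $E(u,g)=\frac12\int_M|du|^2dv_g$ satisfies
\begin{equation}\label{energy}
\frac{dE}{dt}=-\norm{\pt u}_{L^2}^2-\eta^{-2}\norm{\pt g}_{L^2}^2 .
\end{equation}

Rupflin \cite[Theorem 1.1]{R} proved that all initial data $(u_0,g_0)\in H^1(M,N)\times\M$ give rise to a unique weak solution with non-increasing energy on a maximal interval $[0,T)$. It is smooth away from finitely many times, and its singularities in $(0,T)$ are due to the bubbling of harmonic spheres. If $T<\infty$, then the length of the shortest closed geodesic of $(M,g(t))$ tends to zero as $t\nearrow T$.

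Our main result removes this last alternative for generic targets. We write $\Met(N)$ for the space of smooth metrics on $N$ with the $C^\infty$ topology.

\begin{thm}\label{thm:main}
Let $N$ be a closed manifold of dimension at least five. For every $E_0<\infty$ there is an open and dense set $\mathcal G(E_0)\subset\Met(N)$ with the following property. If $G\in\mathcal G(E_0)$, then for every $\gamma\geq2$, every $\eta>0$ and all $(u_0,g_0)\in H^1(M,N)\times\M$ with $E(u_0,g_0)<E_0$, the solution of \eqref{flow} has $T=\infty$.

In particular, for every $G$ in the residual set $\bigcap_{k\in\mathbb N}\mathcal G(k)$, all initial data give rise to a unique weak solution with non-increasing energy on $M\times[0,\infty)$.
\end{thm}

The closest earlier result is due to Rupflin and Topping \cite{RTneg}, who proved that $T=\infty$ if the target contains no non-constant harmonic sphere. By \cite{SU}, that hypothesis fails for \emph{every} metric on $N$ unless $N$ is aspherical. For general targets they showed in \cite{RTglobal} how to continue past a degeneration, by restarting the flow on surfaces of lower genus. Robertson and Rupflin \cite{RR} gave a sufficient condition for degeneration in finite time, and constructed examples for variants of the flow on cylinders. By Theorem \ref{thm:main}, for generic targets the domain never has to be changed, and the asymptotic analysis of \cite{RT,RTZ,HRT} applies to the flow on $M$ itself.

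Theorem \ref{thm:main} rests on a property of the target that does not involve the flow. Let $Z=\R\times S^1$ be the flat cylinder with coordinate $z=s+i\theta$. For a map $u$ defined on a part of $Z$ we denote the tension field by $\tau$ and the Hopf differential by $\phi\,dz^2$, so that $\phi=|u_s|^2-|u_\theta|^2-2i\langle u_s,u_\theta\rangle$. Let $\mathcal U$ be the set of smooth maps $Z\to N$ that are constant near each of the two ends. These can be viewed as spheres in $N$, and we measure how far they are from being minimal by
$$\D(u):=\norm{\tau}_{L^1(Z)}+\norm{\tau}_{L^2(Z)}+\norm{\phi}_{L^1(Z)}.$$

\begin{defn}
We say that $(N,G)$ has \emph{linear quantisation up to $E_0$} if there are a finite set $\mathcal S\subset\R$ and a constant $C$ such that
\begin{equation}\label{Q}
\dist(E(u),\mathcal S)\leq C\,\D(u)\qquad\text{for all }u\in\mathcal U\text{ with }E(u)\leq E_0.
\end{equation}
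\end{defn}

Theorem \ref{thm:main} is the combination of the following two results.

\begin{thm}\label{thm:criterion}
Let $(N,G)$ be a closed manifold of any dimension with linear quantisation up to $E_0$. Then every solution of \eqref{flow} as above with $E(u_0,g_0)<E_0$ has $T=\infty$.
\end{thm}

\begin{thm}\label{thm:generic}
If $\dim N\geq5$ and $E_0<\infty$, then the metrics with linear quantisation up to $E_0$ contain an open and dense subset of $\Met(N)$.
\end{thm}

Estimates of the energy defect in terms of the tension, in the presence of bubbling, go back to Topping \cite{To}. They were obtained for maps between round spheres in \cite{To,Wa}, and near certain bubble trees in analytic targets by Rupflin \cite{R2,R3}. We need to allow all bubble trees, and also long necks. The main obstacle is that branched covers of a non-degenerate minimal sphere can have Jacobi fields. We show that only those Jacobi fields matter which are also stationary with respect to the motion of the branch points, and these can be removed by perturbing the metric. Related difficulties with multiple covers are treated in \cite{Mo2} for unbranched covers of minimal tori and in \cite{We} for holomorphic curves.

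\begin{rmk}
We do not prove that $T=\infty$ for every target, and we make no claim about the exceptional metrics. Nor do we obtain Theorem \ref{thm:main} in dimensions three and four. The dimension is used only to ensure that, generically, minimal spheres have embedded and mutually disjoint images. Our proof of \eqref{Q} does not cover bubble trees that are joined at a point where two sheets cross.
\end{rmk}

\textbf{Outline of the paper}\\
Section \ref{sec:spheres} is devoted to Theorem \ref{thm:generic}. In Section \ref{sec:collar} we derive estimates on a degenerating collar that hold for all targets. In Section \ref{sec:global} we combine these with \eqref{Q} to show that the energy which the collar can still release is at most proportional to the length of its central geodesic. This is too little to collapse the geodesic in finite time, and Theorem \ref{thm:criterion} follows. Two lemmas that adapt known results to our setting are proved in the appendix.

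\section{Almost minimal spheres}\label{sec:spheres}
Let $\Sigma\subset(N,G)$ be a closed embedded minimal surface with normal bundle $\pi:\nu\to\Sigma$. The exponential map identifies points near $\Sigma$ with pairs $(p,h)$, $h\in\nu_p$, and the normal connection defines a horizontal plane at each of them. A plane $\Pi$ that is close to horizontal is the graph of a linear map $L:T_p\Sigma\to\nu_p$. As $\Sigma$ is minimal, the reciprocal of the Jacobian of $\pi|_\Pi$ has the expansion
\begin{equation}\label{J}
J(p,h,L)=1+\tfrac12\big(|L|^2-\langle Wh,h\rangle\big)+O(|h|^3+|L|^3),
\end{equation}
where $W$ is the symmetric endomorphism of $\nu$ that appears in the second variation of area.

By a \emph{covering} of $\Sigma$ we mean a finite, possibly disconnected, covering $w:S\to\Sigma\setminus P$ of the complement of a finite set $P$. We give $S$ the pulled-back metric and set
$$Q_w(h)=\int_S|\na h|^2-\langle Wh,h\rangle$$
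on the space $H_w$ of sections of $w^*\nu$ with $h,\na h\in L^2$. By conformal invariance of the Dirichlet integral, $H_w$ is the space of $H^1$ sections over the closed surface obtained by filling in the punctures of $S$. Hence sections with compact support in $S$ are dense in $H_w$, and $H_w$ embeds compactly into $L^2$. A \emph{Jacobi field} on $w$ is an element of the kernel of $Q_w$.

Let $Y$ be a smooth vector field on $\Sigma$ with flow $f_\lambda$. Its horizontal lift $\tilde Y$ has a flow $\tilde f_\lambda$ which acts on the fibres of $\nu$ by linear isometries. We set
$$\delta Q_w(h;Y):=\frac{d}{d\lambda}\Big|_{\lambda=0}Q_{f_\lambda\circ w}(\tilde f_\lambda\circ h).$$
This is the integral over $S$ of a quadratic form in $(h,\na h)$ whose coefficients are linear in $(Y,\na Y)$. We call a Jacobi field $h$ \emph{balanced} if $\delta Q_w(h;Y)=0$ for every $Y$.

\begin{defn}
A metric $G$ is \emph{admissible up to $E_0$} if the following hold.
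\begin{enumerate}
\item[(A1)] Every non-constant harmonic map $S^2\to(N,G)$ of energy at most $E_0$ is a branched cover of a closed embedded minimal surface, and any two of these surfaces are equal or disjoint.
\item[(A2)] No covering of any of these surfaces carries a non-zero balanced Jacobi field.
\end{enumerate}
\end{defn}

Theorem \ref{thm:generic} follows from the next two propositions.

\begin{prop}\label{prop:Q}
If $G$ is admissible up to $E_0$, then all metrics in a neighbourhood of $G$ have linear quantisation up to $E_0$.
\end{prop}

\begin{prop}\label{prop:generic}
If $\dim N\geq5$, then the metrics that are admissible up to every $E_0$ form a residual subset of $\Met(N)$.
\end{prop}

We begin with Proposition \ref{prop:Q}. Let $\mu_u$ denote the push-forward to $N$ of the energy measure of a map $u$. We use the following form of bubble tree compactness, which is proved in the appendix.

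\begin{lemma}\label{lem:tree}
Let $G_n\to G$ in $\Met(N)$ and $0<\eps_n\to0$. Let $u_n\in\mathcal U$ satisfy $E(u_n)\leq E_0$ and $\D(u_n)\leq\eps_n$ with respect to $G_n$. After passing to a subsequence, there are
\begin{itemize}
\item a finite, possibly empty, disjoint union $\bar S$ of spheres and a harmonic map $w:\bar S\to(N,G)$ that is non-constant on each of them,
\item a finite set $P\subset w(\bar S)$ containing the images of all branch points,
\item conformal embeddings $\iota_n$ into $Z$ of open sets that exhaust $S:=\bar S\setminus w^{-1}(P)$, and sets $Z_n\subset Z$ disjoint from the image of $\iota_n$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] On each compact $K\subset S$ the maps $u_n\circ\iota_n$ converge to $w$ weakly in $W^{2,2}$, and their tension fields have $L^2$ norm at most $C_K\eps_n$.
\item[(ii)] The measures $\mu_{u_n}$ converge weakly to $\mu_w$.
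\item[(iii)] $E(u_n;Z_n)\leq C\eps_n$. For each $\delta>0$ there is a compact $K\subset S$ such that, for large $n$, $u_n$ maps $Z\setminus(Z_n\cup\iota_n(K))$ into the $\delta$-neighbourhood of $P$.
\end{enumerate}
\end{lemma}

Suppose that $G$ is admissible up to $E_0$. Then $\mu=\mu_w$ is the area measure of finitely many disjoint embedded surfaces $\Sigma_i$ with integer multiplicities $k_i$. A Jacobi field on the trivial covering of $\Sigma_i$ is balanced, since in that case $f_\lambda$ is only a reparametrisation. So by (A2) the surface $\Sigma_i$ has no Jacobi fields, and it continues to a $G'$-minimal surface $\Sigma_i(G')$ for $G'$ near $G$. We set $\mathbf a_\mu(G')=\sum k_i\Area_{G'}(\Sigma_i(G'))$.

\begin{lemma}\label{lem:key}
In the situation of Lemma \ref{lem:tree}, if $G$ is admissible up to $E_0$, then $E(u_n)-\mathbf a_\mu(G_n)=O(\eps_n)$.
\end{lemma}

We use the blow-up method for stationary varifolds of Allard \cite{Al}. The non-concentration estimate in Step 4 is in the spirit of Simon \cite{Si}, and Step 5 uses inner variations as in Almgren's work \cite{Alm}.

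\begin{proof}
If $\bar S$ is empty, the claim follows from (iii). Otherwise let $\Sigma=\bigcup\Sigma_i$ and $\sigma_n=|E(u_n)-\mathbf a_\mu(G_n)|$, so that $\sigma_n\to0$. Suppose that $\eps_n=o(\sigma_n)$ along a subsequence. We shall construct a non-zero balanced Jacobi field on $w:S\to\Sigma\setminus P$, contradicting (A2). We are free to enlarge $\eps_n$ as long as $\eps_n=o(\sigma_n)$.

\emph{Step 1: Two reductions.} We apply diffeomorphisms of $N$ that converge smoothly to the identity to arrange that $\Sigma$ is minimal for each $G_n$, with the same normal bundle, fibre metric and normal exponential map. From now on, objects attached to $u_n$ are computed with $G_n$. All constants are uniform in $n$.

We may also assume that $v_n=u_n\circ\iota_n$ converges in $C^1_{loc}(S)$. Indeed, in a fixed Euclidean embedding of $N$ we have $\Delta v_n=\tau(v_n)+O(|dv_n|^2)$. On a smooth compact domain $K\subset S$, solve $\Delta z_n=\tau(v_n)$ with zero boundary values. Then $\norm{z_n}_{W^{2,2}}\leq C_K\eps_n$, while $v_n-z_n$ is bounded in $W^{2,4}$ locally in the interior of $K$. Replace $v_n$ by the projection to $N$ of $v_n-\zeta z_n$, where $\zeta$ is a cut-off function supported in the interior of $K$. The new maps converge in $C^1$ on compact subsets of the interior of $\{\zeta=1\}$. The values of $u_n$, its energy and the conformally invariant norms $\norm\tau_{L^1}$ and $\norm\phi_{L^1}$ change by at most $C_{K,\zeta}\eps_n$. We now let $\{\zeta=1\}$ exhaust $S$ sufficiently slowly, and enlarge $\eps_n$. The $L^2$ norm of the tension will not be used again.

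\emph{Step 2: The first variation of area.} Let $\lambda_1,\lambda_2$ be the singular values of $du_n$, so that $|\phi|=|\lambda_1^2-\lambda_2^2|$. The densities of energy and area differ by $\frac12(\lambda_1-\lambda_2)^2\leq|\phi|$. For a variation field $V$, the densities of their first variations differ by at most $2|\lambda_1-\lambda_2||\na V|$. This is at most $2C|\phi|$ wherever $|\na V|\leq C|du_n|$.

Let $V_n$ be the varifold given by the image of $Z\setminus Z_n$ under $u_n$, counted with multiplicity. By the above and (iii), for every vector field $Y$ on $N$,
\begin{equation}\label{firstvar}
\Big|\int\Div_\Pi Y\,dV_n\Big|\leq C\eps_n\norm Y_{C^1},\qquad\Big|\int 1\,dV_n-E(u_n)\Big|\leq C\eps_n .
\end{equation}
By (iii), the supports of $V_n$ converge to $\Sigma$. Let $B_\delta\subset\Sigma$ be the $\delta$-neighbourhood of $P$ and let $S_\delta=w^{-1}(\Sigma\setminus B_\delta)$. For each $\delta$ and large $n$, the part of $V_n$ over $\Sigma\setminus B_\delta$ is exactly the graph over $S_\delta$ of a section $h_n$ of $w^*\nu$, and $h_n\to0$ in $C^1_{loc}(S)$. Since $|dv_n|$ is locally bounded from below, we can also vary the sheets separately. For sections $k$ supported in a compact set $K\subset S$ we get
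\begin{equation}\label{sheet}
\Big|\frac d{d\lambda}\Big|_{\lambda=0}\int_KJ\big(w,h_n+\lambda k,\na(h_n+\lambda k)\big)\Big|\leq C_K\eps_n\norm k_{C^1}.
\end{equation}

\emph{Step 3: The height controls the energy defect.} For a plane $\Pi$ at $(p,h)$ let $\dd=|h|$, and let $\tl$ be the distance of $\Pi$ from the horizontal plane. Let $Y_0$ be the radial vector field of $\nu$, and let $Y$ be a vector field on $\Sigma$. We claim that
\begin{align}
\Div_\Pi Y_0&\geq c\,\tl^2-C\dd^2,\label{div0}\\
|\Div_\Pi\tilde Y-\Div Y(p)|&\leq C|\na Y(p)|\,\tl^2+C_Y(\dd\,\tl+\dd^2).\label{div1}
\end{align}
For nearly horizontal $\Pi$, the smooth functions $\Div_\Pi Y_0$ and $\Div_\Pi\tilde Y-\Div Y$ are the derivatives of $\log J$ along the flows of $Y_0$ and $\tilde Y$. These flows preserve $\{h=0,L=0\}$, so by \eqref{J} both functions vanish there to second order. Hence they differ by $O(\dd\,\tl+\dd^2)$ from their values on the corresponding plane at $(p,0)$. At $(p,0)$, the first is the trace over $\Pi$ of the projection onto $\nu_p$, which is at least $c\,\tl^2$. The second is the difference of the traces of the tangential tensor $\na Y$ over $\Pi$ and over $T_p\Sigma$, which is $O(|\na Y|\tl^2)$. This proves the claim.

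Set $\alpha_n^2=\int\dd^2\,dV_n$. By \eqref{firstvar} and \eqref{div0},
\begin{equation}\label{tilt}
\int\tl^2\,dV_n\leq C(\alpha_n^2+\eps_n).
\end{equation}
Choose functions $f_n$, bounded in $C^\infty$ and supported in a fixed compact subset of $\Sigma\setminus P$, with mean value one on each $\Sigma_i$. Apply \eqref{firstvar} and \eqref{div1} to the lift of $Y=\na\Delta^{-1}(1-f_n)$, and then use \eqref{J} and \eqref{tilt}. This gives
$$\int1\,dV_n=\int f_n\circ\pi\,dV_n+O(\alpha_n^2+\eps_n)=\mathbf a_\mu(G_n)+O(\alpha_n^2+\eps_n).$$
So $\sigma_n\leq C(\alpha_n^2+\eps_n)$, and therefore $\eps_n=o(\alpha_n^2)$.

\emph{Step 4: A non-zero Jacobi field.} By \eqref{tilt}, a subsequence of $h_n/\alpha_n$ converges weakly in $H^1_{loc}(S)$ to some $h\in H_w$. Dividing \eqref{sheet} by $\alpha_n$, we see that $Q_w(h,k)=0$ for all compactly supported $k$. So $h$ is a Jacobi field. Taking $k=\zeta^2h_n$ with $\zeta\in C_c^\infty(S)$ gives $Q_w(h_n,\zeta^2h_n)=o(\alpha_n^2)$. Comparing with $Q_w(h,\zeta^2h)=0$, we find that the convergence is strong in $H^1_{loc}(S)$.

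Let $r$ be the distance in $N$ from a point of $P$, and let $\zeta$ now be a fixed cut-off function equal to one near that point. The vector field $Y_\delta=\zeta(r^2+\delta^2)^{-1/2}r\na r$ satisfies
$$|Y_\delta|\leq1,\qquad\Div_\Pi Y_\delta\geq\zeta(r^2+\delta^2)^{-1/2}-C.$$
Since $\dd$ is constant in horizontal directions, the derivative of $\dd^2$ along $\Pi$ is $O(\dd\,\tl)$. Inserting $\dd^2Y_\delta$ into \eqref{firstvar} thus yields $\int\zeta\dd^2(r^2+\delta^2)^{-1/2}dV_n\leq C\alpha_n^2+C_\delta\eps_n$. Hence
\begin{equation}\label{noconc}
\limsup_{n\to\infty}\alpha_n^{-2}\int_{\pi^{-1}(B_\delta)}\dd^2\,dV_n\leq C\delta,
\end{equation}
and it follows that $\int_S|h|^2=1$.

\emph{Step 5: The Jacobi field is balanced.} First let $Y$ be divergence free near $P$, with $\na Y=0$ on $P$. Near $P$ it is a rotated gradient, so it is the smooth limit of vector fields $Y_n$ that are divergence free for $G_n$ on a fixed neighbourhood of $P$. Let $\delta$ be small. By \eqref{div1}, \eqref{tilt} and \eqref{noconc},
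$$\limsup_{n\to\infty}\alpha_n^{-2}\Big|\int_{\pi^{-1}(B_\delta)}\Div_\Pi\tilde Y_n\,dV_n\Big|\leq C_Y\delta^{1/2}.$$
The integral over the rest of $V_n$ is the derivative of the area of the graph of $h_n|_{S_\delta}$ along the flow of $\tilde Y_n$. We expand it using \eqref{J}. The constant term contributes $\sum k_i\int_{\Sigma_i\setminus B_\delta}\Div Y_n=0$, and the cubic remainder contributes $o(\alpha_n^2)$. By strong convergence, the quadratic term divided by $\alpha_n^2$ tends to half of the integral defining $\delta Q_w(h;Y)$, restricted to $S_\delta$. Using \eqref{firstvar} and letting first $n\to\infty$ and then $\delta\to0$, we obtain $\delta Q_w(h;Y)=0$.

Vector fields of this type can take arbitrary values on $P$, as one sees by rotating the gradients of functions that are linear in normal coordinates. It thus remains to treat a vector field that vanishes on $P$. Cutting it off near $P$ gives fields of the above type that are bounded in $C^1$ and agree with it outside smaller and smaller neighbourhoods of $P$. Dominated convergence now shows that $h$ is balanced.
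\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
We metrise $\Met(N)$ and the weak topology on measures of mass at most $E_0$. Let $\mathcal K$ be the set of all limits of $\mu_{u_n}$ for sequences as in Lemma \ref{lem:tree}. This set is compact by a diagonal argument.

For each $\mu\in\mathcal K$ there is $\delta_\mu>0$ such that
$$|E(u)-\mathbf a_\mu(G')|\leq\delta_\mu^{-1}\D(u)$$
whenever $u\in\mathcal U$ has $G'$-energy at most $E_0$ and each of $\dist(G',G)$, $\dist(\mu_u,\mu)$ and $\D(u)$ is less than $\delta_\mu$. Otherwise we would find a sequence with energy defects $\sigma_n>n\D(u_n)$, and Lemma \ref{lem:key} would fail for $\eps_n=\sigma_n/n$.

Finitely many of the balls of radius $\delta_\mu$ around $\mu$ cover $\mathcal K$. By the definition of $\mathcal K$, their union contains $\mu_u$ as soon as $G'$ is close to $G$ and $\D(u)$ is below a fixed threshold. For such maps \eqref{Q} holds, with $\mathcal S$ the set of the corresponding numbers $\mathbf a_\mu(G')$. Above the threshold \eqref{Q} is trivial.
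\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Every non-constant harmonic sphere is a branched cover of a prime, that is somewhere injective, branched minimal sphere or projective plane \cite{GOR,Mo}. We use two known results.
\begin{itemize}
\item If $\dim N\geq4$, then for a residual set of metrics these prime surfaces have no branch points. This is due to Moore \cite{Mo}; the passage to the $C^\infty$ topology is written out in the proof of \cite[Lemma 2.2]{Co}.
\item Call a minimal immersion of a closed, possibly disconnected, surface \emph{simple} if each component contains a point at which the immersion is injective. For a residual set of smooth metrics in each conformal class, simple minimal immersions have no non-zero Jacobi fields, and they are embeddings if $\dim N\geq5$. This is due to White \cite{Wh1}, \cite[Theorem 17]{Wh2}.
\end{itemize}
The exceptional set in the second statement is the projection of a Borel set, so it has the Baire property, and it is meagre in $\Met(N)$ by the Kuratowski--Ulam theorem. We apply these results to single prime surfaces and to pairs with different images. For a residual set of metrics, (A1) then holds for all $E_0$, and the surfaces in (A1) have no Jacobi fields.

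Consider the pairs $(G,\Sigma)$ in which $\Sigma$ is a closed embedded $G$-minimal surface without Jacobi fields. They form a second countable space, and the projection to $\Met(N)$ is a local homeomorphism by the implicit function theorem. It therefore suffices to consider one local section $G\mapsto\Sigma(G)$, defined on an open set $U$, and to show that $\Sigma(G)$ satisfies (A2) outside a meagre subset of $U$. We identify the surfaces $\Sigma(G)$ and their normal bundles with fixed ones, continuously in $G$.

Given a finite set $P\subset\Sigma$, choose diffeomorphisms $f_b$ of $\Sigma$, depending smoothly on $b$ in a neighbourhood of a closed Euclidean ball, such that $f_0=\mathrm{id}$ and the sets $f_b(P)$ for $b$ in the ball include all configurations near $P$. Up to isomorphism, $\Sigma\setminus P$ has only countably many finite coverings $w$. So countably many compact families $\{f_b\circ w\}$ contain all coverings of $\Sigma$. Fix one such family. Let $U'$ be the set of $G\in U$ for which some member carries a non-zero balanced Jacobi field. We show that $U'$ is closed in $U$ and has empty interior.

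Lift the $f_b$ smoothly to isometries $\tilde f_b$ of the bundle $\nu$. On the fixed Hilbert space $H_w$ let $Q_b(h)=Q_{f_b\circ w}(\tilde f_b\circ h)$, and let $M_b(h)$ be the corresponding squared $L^2$ norm. For large $K$ the identity
$$(Q_b+KM_b)(T_bh,\cdot)=M_b(h,\cdot)$$
defines compact operators $T_b$ that depend smoothly on $b$ and continuously on $G$. Jacobi fields are the solutions of $h=KT_bh$. So if $(G_n,b_n)$ converges, normalised Jacobi fields subconverge strongly in $H_w$. Being balanced is preserved in the limit, and hence $U'$ is closed.

Now fix $G\in U$ and a smooth function $f$ equal to $\dd^2$ near $\Sigma(G)$. Passing from $G$ to $(1+\lambda f)G$ leaves the minimal surface, its induced metric and its normal connection unchanged, and replaces $Q_b$ by $Q_b+2\lambda M_b$. Let $h\neq0$ be a balanced Jacobi field for this form. Its derivative in $h$ vanishes. Its derivatives in $b$ vanish as well, because $h$ is balanced: the difference between the chosen lift and the horizontal one is just a variation of $h$. Thus $(b,h)$ is a critical point of $Q_b(h)/M_b(h)$ with critical value $-2\lambda$.

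Moreover, $h$ is an eigenvector of $T_b$. Near any $b_0$ and any eigenvalue of $T_{b_0}$, the Riesz projection defines a smooth vector bundle of finite rank that contains all eigenvectors of $T_b$ with nearby eigenvalues. Countably many such bundles contain all eigenvectors. We apply Sard's theorem to $Q_b/M_b$ on each of them, with the zero section removed. It follows that $(1+\lambda f)G\notin U'$ for almost every small $\lambda$. So $U'$ has empty interior.
\end{proof}

\section{Degenerating collars}\label{sec:collar}
In this section $(N,G)$ is any closed manifold, and $(u,g)$ is a solution of \eqref{flow} with $E(u_0,g_0)<E_0$ and $T<\infty$. We only consider times close to $T$, so the solution is smooth. Constants $c,C>0$ may depend on the target and on the solution, but not on time. By \eqref{energy}, the function
$$\PP(t):=1+\norm{\pt u}_{L^2}^2+\norm{\pt g}_{L^2}^2$$
is integrable up to $T$.

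By \cite[Proposition 1.3]{RTglobal} there is a homotopy class whose simple closed geodesic has length $2\pi m(t)\to0$. We set $\bar m(t)=\sup_{[t,T)}m$ and $\Lambda=\log(1/m)$. The collar around this geodesic is the cylinder $|s|<s_*=\frac1m(\frac\pi2-\arctan\sinh(\pi m))$ with metric $g=\rho^2(ds^2+d\theta^2)$, where $\rho=m/\cos(ms)$. We also use the area coordinate $A$ and the weight $\omega$, given by
$$A=m\tan(ms),\qquad dA=\rho^2ds,\qquad\rho^2=m^2+A^2,\qquad\omega:=m^2/\rho^2.$$
At the ends of the collar $|A|=m/\sinh(\pi m)\to1/\pi$.

On the collar, $\tau=\rho^2\pt u$ and $e=\frac12(|u_s|^2+|u_\theta|^2)$ refer to the flat metric, and integrals are taken with respect to $ds$ or $ds\,d\theta$ unless indicated otherwise. We define functions of $s$ by
$$\xi=\int_{S^1}\phi\,d\theta,\qquad\psi=\Rea\xi,\qquad q=|\xi|-\psi,\qquad\vartheta=\int_{S^1}|u_\theta|^2d\theta .$$
They satisfy
\begin{equation}\label{xi}
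\xi'=2\int_{S^1}\langle\tau,u_s-iu_\theta\rangle,\qquad\tfrac12|\xi|\leq\int_{S^1}e=\tfrac12\psi+\vartheta,\qquad0\leq q\leq2\vartheta .
\end{equation}
Our estimates involve the following functions of time:
\begin{gather*}
I=\frac12\int\omega|\xi|,\qquad D^2=\int_{\{\rho\leq3\sqrt m\}}\omega|\pt u|^2dv_g=m^{-2}\int_{\{\rho\leq3\sqrt m\}}\omega^2|\tau|^2,\\
X=I+\sqrt m\,D+m,\qquad\RR=m(1+\Lambda D).
\end{gather*}
One should think of $I$ as the weighted energy of the necks, and of $\RR$ as an error term. Note that
\begin{equation}\label{RX}
\RR\leq m+\sqrt m\Lambda X\leq CX.
\end{equation}

The motion of the metric is described by the next lemma. It is derived from results of \cite{RTneg} in the appendix.

\begin{lemma}\label{lem:metric}
Let $c_0=\eta^2/4\pi^2$. There is a complex number $b=b(t)$ such that
$$(m^2)'=-\Rea b,\qquad b=c_0m\int\omega\xi+O(m^3),\qquad|b|\leq Cm^{3/2}\PP^{1/2}.$$
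On $\{|A|\leq\frac18\}$ we have $|\pt g-\Rea(b\,dz^2)|_g+|\pt A|\leq C\rho^4$, where $\pt A$ is the derivative at a fixed point of $M$.
\end{lemma}

We also recall two standard estimates for regions of small energy.

\begin{lemma}[{\cite[Lemma 2.3]{RR}, \cite[Lemma 2.2]{HRT}}]\label{lem:angular}
There are $\eps_0,C>0$, depending only on $(N,G)$ and $E_0$, with the following property. Let $u:[s_-,s_+]\times S^1\to N$ be smooth with energy at most $E_0$, and let $\B$ be the set of $s$ with $E(u;[s-1,s+1]\times S^1)\geq\eps_0$. If $s$ has distance $r\geq3$ from $\B\cup\{s_\pm\}$, then
$$\vartheta(s)\leq Ce^{-r}+C\TT(s),\qquad\TT(s):=\int e^{-|s-s'|}|\tau|^2ds'd\theta .$$
Moreover, on $[s-1,s+1]\times S^1$ the $W^{2,2}$ distance of $u$ from a constant is at most $C(\norm{du}_{L^2}+\norm\tau_{L^2})$, with the norms taken over $[s-2,s+2]\times S^1$.
\end{lemma}

We apply this on the cylinder $\{\rho\leq3\sqrt m\}$, to which $\B$ and $\TT$ refer from now on. The following lemma shows that $\xi$ is almost real and positive. It sharpens \cite[Lemma 2.1]{RR}, and we follow the idea of that proof.

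\begin{lemma}\label{lem:defect}
Let $\Omega$ be the set of $s$ with $\rho(s)\geq2\sqrt m$ or $\dist(s,\B)\geq4\Lambda$. Then
\begin{equation}\label{defect}
\int_\Omega\omega\vartheta+\int\omega q\leq C\RR .
\end{equation}
Consequently
\begin{equation}\label{mprime}
m'=-c_0I+O(\RR)\qquad\text{and}\qquad X\leq C\sqrt{m\PP}.
\end{equation}
\end{lemma}

\begin{proof}
Where $\rho\geq2\sqrt m$ we have $\omega\leq m$, so this region contributes at most $Cm$. On the rest of $\Omega$, Lemma \ref{lem:angular} gives $\vartheta\leq Cm^4+C\TT$, and hence $\vartheta\leq Cm^4+C\sqrt{\vartheta\TT}$. Since $|\partial_s\log\rho|\leq\rho$, the integral of $\omega^2\TT$ over this set is at most $Cm^2D^2$. As $\int\vartheta\leq2E_0$, the Cauchy--Schwarz inequality yields
$$\int_\Omega\omega q\leq2\int_\Omega\omega\vartheta\leq Cm(1+D).$$

By the energy bound, the complement of $\Omega$ has measure at most $K\Lambda$ for some constant $K$. If $s\notin\Omega$, then $[s-K\Lambda,s+K\Lambda]$ meets $\Omega$ in a set of measure at least $K\Lambda$, and $\omega$ varies by a bounded factor on this interval. We compare $q(s)$ with the average of $q$ over that set, using $|q'|\leq2|\xi'|$ and \eqref{xi}:
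$$\omega q(s)\leq\frac C\Lambda\int_\Omega\omega q+C\int_{\{\rho\leq3\sqrt m\}}\omega|\tau||du|\leq\frac C\Lambda m(1+D)+CmD .$$
Integrating over the complement of $\Omega$ proves \eqref{defect}. Since $\frac12\int\omega\psi=I-\frac12\int\omega q$, Lemma \ref{lem:metric} gives the formula for $m'$. It also gives $|m'|\leq C\sqrt{m\PP}$, and the bound on $X$ follows.
\end{proof}

As in \cite{RTneg}, we shall control $m$ through weighted energies. For a weight $\varphi=\varphi(A,t)$ we write $E_\varphi=\int\varphi e$.

\begin{lemma}\label{lem:weighted}
Let $0\leq\varphi\leq1$ be smooth in $A$, $C^1$ in $t$, and supported in $\{|A|\leq\frac18\}$. Then
\begin{equation}\label{evol}
\begin{aligned}
E_\varphi'\leq&-\int\varphi|\pt u|^2dv_g+\int\varphi_te+\frac12\int\rho^2\varphi_{AA}\psi-\frac{c_0I}m\int\varphi\omega|\xi|\\
&+C\frac{I\RR}m+C\sup\rho^4(\varphi+|\varphi_A|).
\end{aligned}
\end{equation}
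If $\varphi$ does not depend on $t$, then also $|E_\varphi'|\leq C(1+\sup\rho|\varphi_A|)\PP$.
\end{lemma}

\begin{proof}
The motion of the metric changes the energy measure at the rate $-\frac14\langle\Rea\Phi,\pt g\rangle dv_g$. So by Lemma \ref{lem:metric}, up to an error of the size of the last term in \eqref{evol}, $E_\varphi'$ equals
\begin{equation}\label{identity}
-\int\varphi|\pt u|^2dv_g+\int\varphi_te-\int\varphi_A\langle\tau,u_s\rangle-\frac1{2m^2}\Rea\Big(\bar b\int\varphi\omega\xi\Big).
\end{equation}
The third term is bounded by $C\sup\rho|\varphi_A|\,\PP^{1/2}$, and the fourth by $|b|I/m^2\leq C\PP$. This gives the last claim.

By \eqref{xi}, the third term equals $-\frac12\int\varphi_A\psi'=\frac12\int\rho^2\varphi_{AA}\psi$. In the fourth term we insert the formula for $b$. The inequality $1-\cos(\alpha-\beta)\leq2(1-\cos\alpha)+2(1-\cos\beta)$ shows that
$$\Rea\big(\bar\xi(s)\xi(s')\big)\geq|\xi(s)||\xi(s')|-2q(s)|\xi(s')|-2|\xi(s)|q(s').$$
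By \eqref{defect}, the fourth term is therefore at most $-\frac{c_0I}m\int\varphi\omega|\xi|+CI\RR/m$.
\end{proof}

We fix a cut-off function $0\leq\zeta\leq1$ that is supported in $[-1,1]$ and equals one on $[-\frac12,\frac12]$. The next lemma locates the energy that is lost in the collar; compare \cite[Theorem 1.4]{RTglobal}.

\begin{lemma}\label{lem:conc}
There is a number $E_*$ such that $E(u(t);\{|A|\leq r(t)\})\to E_*$ as $t\nearrow T$, for every function $r(t)\to0$ with $\liminf r/\bar m>0$.
\end{lemma}

\begin{proof}
For fixed small $r$ let $\mathcal E_r(t)=\int\zeta(A/r)e$. By Lemma \ref{lem:weighted} this has a limit $\mathcal E_r(T)$, and
$$|\mathcal E_r(t)-\mathcal E_r(T)|\leq C\big(1+\bar m(t)/r\big)\int_t^T\PP .$$
Since $\mathcal E_{r'}\leq\mathcal E_r$ for $r'\leq r/2$, the limit $E_*=\lim_{r\to0}\mathcal E_r(T)$ exists. The claim follows because the energy on $\{|A|\leq r\}$ lies between $\mathcal E_r$ and $\mathcal E_{2r}$.
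\end{proof}

Taking $r=\sqrt{\bar m}$, we obtain in particular
\begin{equation}\label{upper}
E_\omega\leq E_*+o(1)\qquad\text{as }t\nearrow T.
\end{equation}

\section{Global existence of solutions}\label{sec:global}
We remain in the setting of Section \ref{sec:collar}, and now assume that the target has linear quantisation up to $E_0$. To prove Theorem \ref{thm:criterion} we have to reach a contradiction. The hypothesis enters only through the following lemma. It is essential that the integral on the right of \eqref{sharp} carries the exact factor $\frac12$.

\begin{lemma}\label{lem:static}
Let $\kappa\in(0,1)$. At all times sufficiently close to $T$ at which $m\geq\bar m/4$, we have $\B\subset\{|s|\leq\frac1{7m}\}$ and
\begin{equation}\label{crude}
\big|E(u;\{|A|\leq m\})-E_*\big|+\int_{\{|A|\geq m\}}\omega e\leq CX.
\end{equation}
If moreover $\B\subset\{|s|\leq\kappa m^{-1/2}\}$, then for every weight $0\leq\varphi\leq\omega$
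\begin{equation}\label{sharp}
E_\varphi-E_*\leq\frac12\int\varphi|\xi|+C\kappa X+Cm^{1/4}X^{3/4}.
\end{equation}
The constants do not depend on $\kappa$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:conc}, the energy on $\{m/8\leq|A|\leq4\sqrt m\}$ tends to zero at the times under consideration. Since $|A|\geq m^2|s|$, the claim about $\B$ follows. For any fixed $X_0\in(0,1)$ we may assume that $X\leq X_0$, as otherwise \eqref{crude} is trivial and \eqref{sharp} follows from \eqref{upper}.

We take $L=\frac1{7m}$ to prove \eqref{crude}, and $L=\kappa m^{-1/2}$ to prove \eqref{sharp}. In both cases $\B\subset[-L,L]$, and so $\{|s|\geq2L\}\subset\Omega$. By \eqref{xi} and \eqref{defect}, for $0\leq\varphi\leq\omega$,
\begin{equation}\label{outer}
\int_{\{|s|\geq2L\}}\varphi e\leq\frac12\int\varphi|\xi|+C\RR\leq CX.
\end{equation}
Set $v=m^{1/4}X^{3/4}$, so that $m\leq v\leq X$ and $\RR\leq Cv$. In view of \eqref{outer}, both claims follow once we show that
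\begin{equation}\label{inner}
\big|E(u;\{|s|\leq3L\})-E_*\big|\leq C\min(1,L\sqrt m)X+Cv .
\end{equation}

On the central part $\{|A|\leq m\}=\{|s|\leq\frac\pi{4m}\}$ we have $\omega\geq\frac12$ and $\norm\tau_{L^2}\leq CmD$. The average of $|\xi|$ over it is at most $CmI$, so \eqref{xi} gives $|\xi|\leq Cm(I+D)\leq C\sqrt mX$ there. Together with $\int\omega|\xi|\leq2X$ this yields
\begin{equation}\label{in1}
\int_{-3L}^{3L}|\xi|\leq C\min(1,L\sqrt m)X .
\end{equation}
The two cylinders $\{2L\leq\pm s\leq\frac\pi{4m}\}$ have length at least $c/m$ and, by \eqref{outer}, energy at most $CX$. On them the same argument gives
$$|\xi|\leq CmI+CmD\sqrt X\leq Cv^2 .$$
There we also have $\vartheta\leq Cm^4+Cm^2D^2\leq Cv^2$, by Lemma \ref{lem:angular}. By \eqref{xi} and the second part of that lemma, $u$ is within $Cv$ of a constant in $W^{2,2}$ on each of the cylinders $\{|s\mp3L|\leq1\}$.

Interpolating and projecting to $N$, we obtain $\tilde u\in\mathcal U$ that equals $u$ for $|s|\leq3L$, is constant for $\pm s\geq3L+1$, and is within $Cv$ of a constant in $W^{2,2}$ in between. Thus $E(\tilde u)=E(u;\{|s|\leq3L\})+O(v^2)$, which is at most $E_0$ because $v\to0$. Also
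$$\norm{\tau(\tilde u)}_{L^2}\leq Cv,\qquad\norm{\tau(\tilde u)}_{L^1}\leq C\sqrt L\,mD+Cv\leq C\min(1,L\sqrt m)X+Cv .$$
The function $\frac1{2\pi}(\coth(z/2)-\operatorname{sign}s)$ is integrable on $Z$. Its convolution with $\partial_{\bar z}\phi(\tilde u)$ is the difference between $\phi(\tilde u)$ and its mean over circles. Since $|\partial_{\bar z}\phi|\leq C|\tau||du|$, this difference has $L^1$ norm at most $Cv$. With \eqref{in1} we conclude that
$$\D(\tilde u)\leq C\min(1,L\sqrt m)X+Cv .$$

Finally, $|E(\tilde u)-E_*|\leq CX_0+o(1)$ by \eqref{outer} and Lemma \ref{lem:conc}. If $X_0$ is chosen small, then $E_*$ is the point of the finite set $\mathcal S\cup\{E_*\}$ that is closest to $E(\tilde u)$. So $|E(\tilde u)-E_*|\leq\dist(E(\tilde u),\mathcal S)$, and \eqref{Q} gives \eqref{inner}.
\end{proof}

As a first consequence, the error in \eqref{mprime} has only a bounded effect on $\log m$.

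\begin{lemma}\label{lem:integrable}
The function $\RR/m=1+\Lambda D$ is integrable up to $T$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be a time interval near $T$ on which $r/4\leq m\leq\bar m\leq r$ for some constant $r$. We claim that
\begin{equation}\label{dyadic}
\int_{\mathcal J}\Lambda D\,dt\leq Cr^{1/8}.
\end{equation}
Choose a smooth function $0<f\leq1$ with $f=1$ on $[-1,1]$ and $f(y)=y^{-2}$ for $|y|\geq2$, and let $\varphi=\zeta(8A)f(A/r)$. On $\mathcal J$ we have $\varphi+\rho|\varphi_A|+\rho^2|\varphi_{AA}|\leq C\omega$, and $\varphi\geq c\omega$ where $\rho\leq3\sqrt m$. By \eqref{crude}, \eqref{evol} and \eqref{mprime},
$$|E_\varphi-E_*|\leq C\sqrt{r\PP},\qquad E_\varphi'\leq-cD^2+CX(1+\Lambda D)\leq-cD^2+Cr^{1/3}\PP .$$
Let $\mathcal J'\subset\mathcal J$ be the set where $\PP\leq r^{-1/3}$. On it $|E_\varphi-E_*|\leq Cr^{1/3}$. Integrating between any two times in $\mathcal J'$ therefore shows that $\int_{\mathcal J'}D^2\leq Cr^{1/3}$. On $\mathcal J\setminus\mathcal J'$ we have $D\leq\PP^{1/2}\leq r^{1/6}\PP$. Hence $\int_{\mathcal J}D\leq Cr^{1/6}$, which gives \eqref{dyadic}.

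Next we show that $m>\bar m/2$ near $T$. If this fails at a time $t$, let $r=\bar m(t)$. There is then an interval $\mathcal J\subset[t,T)$ on which $r/2\leq m\leq r$ and along which $m$ goes from $r/2$ to $r$. By \eqref{mprime} and \eqref{dyadic},
$$\log2\leq C\int_{\mathcal J}(1+\Lambda D)\leq C(T-t)+Cr^{1/8},$$
which is impossible for $t$ near $T$. So \eqref{dyadic} applies to the intervals $\{2^{-k-1}<\bar m\leq2^{-k}\}$ for all large $k$. Summing over $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that $T<\infty$. By \eqref{mprime} and Lemma \ref{lem:integrable} we can define
$$a(t)=m(t)\exp\Big(-\frac12+\int_t^T\frac{m'+c_0I}m\Big).$$
Near $T$ this non-increasing function satisfies
\begin{equation}\label{a}
a'=-\frac{c_0I}m\,a,\qquad a\leq m\leq\bar m\leq2a .
\end{equation}
In particular, Lemma \ref{lem:static} applies at all times near $T$.

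\emph{Step 1: Choice of the weight.} Let $\kappa>0$ be small; it will be fixed in Step 2, and the constants $c,C$ do not depend on it. For sufficiently small $x_0=x_0(\kappa)\in(0,1)$ there is a smooth even function $\chi:\R\to[\frac12,1]$, non-increasing on $[0,1]$ and constant on $[1,\infty)$, such that
$$\chi(x)=1-\kappa^{-3}x^2\ \text{ for }|x|\leq x_0,\qquad-2\kappa^{-3}\leq\chi''\leq\kappa,\qquad|\chi'|\leq\kappa .$$
Given $t_0$ close to $T$, let $R=x_0^2/(2a(t_0))$. Then $Rm\leq x_0^2$ on $[t_0,T)$, and $R\to\infty$ as $t_0\nearrow T$. We assume that $R\geq\kappa^{-4}$, and set
$$y=\frac Aa,\qquad\varphi=\zeta(8A)\frac{\chi(\sqrt R\,y)}{1+y^2},\qquad F=E_\varphi-E_*,\qquad I_\varphi=\frac12\int\varphi|\xi| .$$
The sharp peak of $\chi$ penalises bubbles that lie away from the centre of the collar.

We have $\varphi\leq\omega$ everywhere and $\varphi\geq\omega/8$ on $\{|A|\leq\frac1{16}\}$. Hence $I_\varphi\geq I/8-Cm^2$. Direct differentiation gives
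\begin{gather*}
\rho|\varphi_A|\leq C\sqrt R\,\omega,\qquad-C\kappa^{-3}R\,\omega\leq\rho^2\varphi_{AA}\leq C\kappa R\,\omega,\\
\varphi_t\leq-\frac{2c_0I}m\,\frac{y^2}{1+y^2}\,\varphi\leq-\frac{2c_0I}m(1-\omega)\varphi .
\end{gather*}
Since $\int_{S^1}e\geq\frac12|\xi|$, the second and fourth terms on the right of \eqref{evol} add up to at most $-2c_0I\,I_\varphi/m$. In the third term we write $\psi=|\xi|-q$ and use \eqref{defect}. The last term is at most $C\sqrt R\,m^2\leq Cm$. We arrive at
\begin{equation}\label{Fprime}
F'\leq-\frac18D^2-2c_0\frac{I\,I_\varphi}m+C\kappa RI+C\kappa^{-3}R\,\RR+C\frac{I\RR}m .
\end{equation}

\emph{Step 2: For suitable $\kappa$ and $t_0$ we have $F<Ra$ on $[t_0,T)$.} Since $Ra(t_0)=x_0^2/2$, this holds at $t_0$ by \eqref{upper}, provided $t_0$ is close to $T$. Suppose that there is a first time at which $F=Ra$. At this time \eqref{crude} gives
\begin{equation}\label{contact}
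Rm\leq2F\leq CX .
\end{equation}
We claim that also
\begin{equation}\label{Fsharp}
F\leq I_\varphi+C\kappa X .
\end{equation}
If $\B\subset\{|s|\leq\kappa m^{-1/2}\}$, this follows from \eqref{sharp}, because $m^{1/4}X^{3/4}\leq CR^{-1/4}X\leq C\kappa X$. Otherwise, $\{|A|\leq m\}$ contains a cylinder with energy at least $\eps_0$ on which $|y|\geq m|s|\geq\frac12\kappa\sqrt m$. On this cylinder
$$\varphi\leq\chi\big(\tfrac12\kappa\sqrt{Rm}\big)=1-\frac{Rm}{4\kappa}.$$
So \eqref{crude} yields $0<F\leq CX-\eps_0Rm/(4\kappa)$. Hence $F\leq Rm\leq C\kappa X$, and \eqref{Fsharp} holds in this case too.

We now combine \eqref{a}, \eqref{Fprime}, \eqref{contact} and \eqref{Fsharp} to get
$$a\Big(\frac Fa\Big)'=F'+\frac{c_0I}mF\leq-\frac18D^2-\frac{c_0}8\frac{I^2}m+C\kappa\frac{X^2}m+C\kappa^{-3}\frac{X\RR}m .$$
By \eqref{contact} we have $m\leq CX/R$. For large $R$ this implies $D^2+I^2/m\geq X^2/(8m)$, and by \eqref{RX} it gives $\RR\leq(C/R+\sqrt m\Lambda)X$. Therefore
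$$a\Big(\frac Fa\Big)'\leq\Big(-c+C\kappa+C\kappa^{-3}\big(R^{-1}+\sqrt m\Lambda\big)\Big)\frac{X^2}m .$$
This is negative if we fix first $\kappa$ small and then $t_0$ close to $T$. But $F/a$ cannot have a negative derivative when it first reaches $R$. This completes Step 2.

\emph{Step 3: Conclusion.} From now on constants may depend on $\kappa$ and $R$. Since $\sqrt m\Lambda\to0$, Young's inequality turns \eqref{Fprime} into
$$F'\leq-c\,I^2/m+Cm$$
for $t$ near $T$. By Lemma \ref{lem:conc}, the energy on $\{|y|\leq\delta\}$ tends to $E_*$ for every $\delta>0$. Together with \eqref{upper}, this shows that $F\to0$ as $t\nearrow T$. Integrating and using Step 2, we obtain
$$\int_t^T\frac{I^2}m\leq Ca(t).$$
On the other hand, $|(\sqrt a)'|\leq CI/\sqrt m$ by \eqref{a}, and $a\to0$ as $t\nearrow T$. So
$$a(t)\leq C(T-t)\int_t^T\frac{I^2}m\leq C(T-t)\,a(t).$$
As $a(t)>0$, this is false for $t$ close to $T$. Hence $T=\infty$.
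\end{proof}

\appendix
\section{Appendix}
\subsection{Proof of Lemma \ref{lem:tree}}
We pass to a subsequence with $\norm{G_n-G}_{C^n}\leq2^{-n^2}$. There is then a smooth family of metrics $G^x$, $x\in S^1$, with $G^0=G$ and $G^x=G_n$ near $x=2^{-n}$. The manifolds $(N,G_n)$ and $(N,G)$ are totally geodesic slices of $(N\times S^1,G^x+dx^2)$. We may therefore use results that are stated for a fixed target.

Let $\B_n$ be the set associated to $u_n$ in Lemma \ref{lem:angular}. After passing to a subsequence, $\B_n$ lies within a bounded distance of finitely many points $s_n^j\in\B_n$ whose mutual distances tend to infinity. Let $r_n(s)$ be the distance from $s$ to these points, with $r_n=\infty$ if there are none.

We apply the bubble tree theorem, in the form \cite[Theorem 1.5]{HRT}, to the translates of $u_n$ by $s_n^j$. It states that a sequence with bounded energy and with tension tending to zero in $L^2$ subconverges to a harmonic map and finitely many harmonic spheres at mutually separated shrinking scales. After the rescaled spheres are subtracted, the convergence holds in $W^{1,2}\cap L^\infty$ on compact sets. The limit map on $Z$ extends smoothly over the two ends \cite{SU}.

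Let $w$ consist of all the non-constant spheres obtained in this way, and let $\iota_n$ be the corresponding translations and dilations. Let $P$ consist of the values of the constant components and the images of all attaching points, ends and branch points. Each tree has connected image and energy at least $\eps_0$, so $P\subset w(\bar S)$. Blowing up does not increase the $L^2$ norm of the tension, and no energy concentrates on $S$. So the small energy estimate gives (i).

It remains to consider the long cylinders between the trees. By \eqref{xi} and Lemma \ref{lem:angular}, where $r_n$ is large,
\begin{equation}\label{neck}
\int_{S^1}e\leq\tfrac12|\xi|+Ce^{-r_n}+C\TT,\qquad\text{and}\qquad\int_\R(|\xi|+\TT)\leq C\eps_n .
\end{equation}
The energy on $\{r_n\geq r\}$ is thus at most $Ce^{-r}+C\eps_n$, which gives (ii). It also shows that $Z_n=\{r_n\geq\eps_n^{-1/2}\}$ has energy at most $C\eps_n$.

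Finally, we divide a component of $\{r\leq r_n\leq\eps_n^{-1/2}\}$ into $O(\eps_n^{-1/2})$ cylinders of unit length, and bound the oscillation on each by the second part of Lemma \ref{lem:angular}. By \eqref{neck} and the Cauchy--Schwarz inequality, the total oscillation on the component is at most $Ce^{-r/2}+C\eps_n^{1/4}$. For large $r$ and then large $n$, the circles on which $r_n=r$ are mapped close to $P$, and hence so is the whole component. On $\{r_n\leq r\}$ we have the $L^\infty$ convergence to the trees. Together these facts prove (iii).\qed

\subsection{Proof of Lemma \ref{lem:metric}}
On the collar we expand $\frac{\eta^2}4P_g\Phi=\sum_kb_ke^{kz}dz^2$ and set $b=b_0$. The first variation of the length of the central geodesic gives $(m^2)'=-\Rea b$. The Fourier modes are orthogonal in $L^2$, and $\norm{dz^2}_{L^2}^2\geq cm^{-3}$ on the collar. So $|b|\leq Cm^{3/2}\norm{\pt g}_{L^2}$.

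By \cite[Lemma 2.2]{RTneg}, if a hyperbolic metric moves with velocity $\Rea(P_g\Psi)$, then the length $\ell$ of a short closed geodesic satisfies
$$\Big|\ell'+\frac{\ell^2}{16\pi^3}\Rea\langle\Psi,dz^2\rangle_{L^2(\text{collar})}\Big|\leq C\ell^2\norm\Psi_{L^1}.$$
We apply this to $\Psi=\frac{\eta^2}4\Phi$, for which $\langle\Psi,dz^2\rangle=\eta^2\int\rho^{-2}\xi$, and also to $i\Psi$. This gives the real and imaginary parts of the formula for $b$.

By \cite[Section 4]{RTneg}, the projection $P_g$ is bounded on $L^1$ in terms of the genus alone. Hence $|b_k|\leq Ce^{-|k|(s_*-1)}$. On $\{|A|\leq\frac18\}$ we have $s_*-|s|\geq\max(2,c/\rho)$. So $k=\pt g-\Rea(b\,dz^2)$ satisfies $|k|_g+|\na k|_g\leq Ce^{-c/\rho}$ there.

It remains to estimate $\pt A$. We have $A=m\sinh r$, where $r$ is the signed distance from the central geodesic. So $\pt A$ depends linearly on the restriction of $\pt g$ to the collar, and we can treat its two parts separately. The tensor $\Rea(b\,dz^2)$ is the derivative at $\lambda=0$ of the hyperbolic metrics
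$$\rho_\lambda^{-2}dA^2+\rho_\lambda^2\big(d\theta-\lambda\,(\operatorname{Im}b)\,\rho^{-4}dA\big)^2,\qquad\rho_\lambda^2=A^2+m^2-\lambda\Rea b .$$
These all have the same area coordinate $A$, so this part contributes nothing.

The part $k$ does not change $m$ to first order. The normal velocity $f$ that it gives to the geodesic solves $f''-f=O(|\na k|_g)$ with respect to arclength. By the maximum principle, $|f|\leq Ce^{-c/m}$. The first variation of the distance is bounded by $|f|$ plus the integral of $|k|_g$ along the perpendicular from the given point to the geodesic. Since $\rho=m\cosh r$, this is at most $Ce^{-c'/\rho}$. Hence $|\pt A|\leq C\rho e^{-c'/\rho}\leq C\rho^4$.\qed

\end{document}
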